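\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\up}{{\wedge}}
\newcommand{\dn}{{\vee}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}

\begin{document}
\title{Duality in Fock representations\\ without complete reducibility}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Howe duality for the supergroups $GL(m|n)$ and $OSp(m|2n)$, for all $m$ and $n$, on Fock spaces of fermions and bosons. The partner may be an infinite rank affine algebra, or a general linear or orthosymplectic Lie superalgebra of any finite rank. These Fock spaces are usually not completely reducible. We show that their irreducible quotients, and likewise their irreducible submodules, still form the graph of a bijection. We compute this bijection and find all submodules of every multiplicity space. An example shows that the duality does not extend to mixed Fock spaces with zero modes.
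\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Let a dual pair $(G,\g')$ act on a Fock space $\F$. If $G$ acts completely reducibly, then $\F=\bigoplus L\otimes D$, where the irreducible modules $L$ and $D$ determine each other \cite{H1}. Without complete reducibility, Howe duality is the assertion that the pairs $(L,D)$ for which $L\otimes D$ is a quotient of $\F$ form the graph of a bijection, each pair occurring once. Howe proved this for real reductive groups \cite{H2}.

Wang \cite{W}, extending work of Frenkel \cite{F} and of Kac and Radul \cite{KR}, decomposed Fock spaces of free fields under dual pairs in which $\g'$ is $\widehat{\gl}$, $b_\infty$, $c_\infty$ or $d_\infty$. Apart from at most one neutral field, his fields are all fermions or all bosons. With more mixing, $G$ becomes a supergroup whose representations are not completely reducible.

Most later dualities for superalgebras also rest on complete reducibility; see for example \cite{ChW,CZ,CKW}. Merino and Salmasian \cite{MS} classified the dual pairs in an orthosymplectic supergroup and proved a double commutant theorem for all of them. They deduced Howe duality when $G$ is $OSp(1|2n)$; see also \cite{LM}. In the non-semisimple range, the pair $(\mathfrak{osp}(m|2n),\mathfrak{sl}_2)$ was analysed by Coulembier \cite{C} and by L\'avi\v cka and \v Sm\'id \cite{LS}. We know of no general result in that range.

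In this paper we prove Howe duality for $G=GL(m|n)$ and $G=OSp(m|2n)$ on the Fock space of every $G$-stable polarization (Theorem \ref{main}). There is no condition on $m$, on $n$ or on the rank of $\g'$, and both members of the pair may be super. The table lists the three series that contain Wang's pairs with fields indexed by $\frac12+\Z$.

\begin{center}\small
\begin{tabular}{|l|l|l|c|l|}\hline
$G$ & fields & $\g'$ & central charge & cases in \cite{W}\\ \hline
$GL(m|n)$ & $m$ fermion pairs, $n$ ghost pairs & $\widehat{\gl}$ & $m-n$ & $mn=0$\\ \hline
$OSp(m|2n)$ & $m$ neutral fermions, $n$ ghost pairs & $d_\infty$ & $m/2-n$ & $n=0$ or $m\le1$\\ \hline
$OSp(m|2n)$ & $m$ neutral bosons, $n$ fermion pairs & $c_\infty$ & $n-m/2$ & $n=0$ or $m\le1$\\ \hline
\end{tabular}
\end{center}

We also describe the whole multiplicity space $\Hom_G(L,\F)$. It is multiplicity free, its composition factors are the vertices of an explicit rooted tree, and its submodules are the sets of vertices closed under moving towards the root. The root is the partner of $L$.

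If $\F$ contains the injective hull of $L$, uniqueness of the partner follows formally from the double commutant theorem. In finite rank this hull is often absent, and two facts take its place. First, the indecomposable tensor representations with socle $L$ embed in one another along a tree of Young diagrams (Proposition \ref{embed}). Second, the first common ancestor of two diagrams in this tree is their union (Lemma \ref{union}). The diagrams allowed by a given rank are those in a hook, and a hook is closed under unions.

We rely on the description of Deligne's categories by Comes and Wilson \cite{CW} and by Comes and Heidersdorf \cite{CH}. The technique of removing cups by translation functors comes from Cox and De Visscher \cite{CD} and from Brundan and Stroppel \cite{BS}. Our argument recovers along the way that indecomposable tensor representations have irreducible socle. That fact is due to \cite{BS} for $GL$ and to Heidersdorf, Nehme and Stroppel \cite{HNS} for $OSp$.

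Wang's pairs with $b_\infty$ use fermions indexed by $\Z$. If bosons indexed by $\Z$ are added, the supergroup no longer acts, and we show that duality can fail for its Lie superalgebra (Proposition \ref{fail}). The queer and periplectic pairs of \cite{MS} do not occur in \cite{W}, and we do not settle them in finite rank.

Section 1 sets up the Fock spaces. Section 2 recalls the parametrization of tensor representations and proves the combinatorial lemmas. The embeddings are constructed in Section 3 and the duality is proved in Section 4. Section 5 gives the counterexample.

\medskip\noindent
Conventions: the ground field is $\C$, and $S(\cdot)$ is the supersymmetric algebra. Modules are considered up to parity shift, and $\Hom$ includes odd maps. The transpose of a partition $\lambda$ is $\lambda'$.

\section{Dual pairs and their Fock spaces}

\subsection{The supergroups}
We treat two cases together.
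\begin{center}
\begin{tabular}{lllll}
Case $GL$: & $G=GL(m|n)$, & $V=\C^{m|n}$, & $\delta=m-n$, & $d=\min(m,n)$;\\
Case $OSp$: & $G=OSp(m|2n)$, & $V=\C^{m|2n}$, & $\delta=m-2n$, & $d=\min(\lfloor m/2\rfloor,n)$.
\end{tabular}
\end{center}
Here $V\neq0$, and the even subgroup of $OSp(m|2n)$ is the full $O(m)\times Sp(2n)$. Let $\Rep G$ be the category of finite dimensional $G$-modules on which the parity automorphism of $V$, viewed as an element of $G$, acts as the parity. It has enough injectives, and these coincide with the projectives. It also has an exact duality which respects tensor products and Schur functors and fixes every irreducible module. In case $OSp$ this is the ordinary dual. In case $GL$ it is the dual twisted by minus the supertranspose.

Let $\Lambda$ be the set of pairs of partitions $\lambda=(\lambda^+,\lambda^-)$ in case $GL$, and the set of partitions in case $OSp$. Inclusions and unions refer to Young diagrams and are taken componentwise.

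\subsection{The Fock space $\F$}
Let $U=\C^{p|q}$ and $U'=\C^{p'|q'}$, where each dimension is finite or countably infinite. Put
\[
\F=S(V\otimes U\oplus V^*\otimes U')\quad(GL),\qquad \F=S(V\otimes U)\quad(OSp).
\]
Let $\g'$ be the span of $1$ and the $G$-invariant quadratic expressions in the creation and annihilation operators. Then
\[
\g'=\g'_-\oplus(\kk\oplus\C)\oplus\g'_+ ,
\]
where $\kk$ is $\gl(U)\oplus\gl(U')$, respectively $\gl(U)$. The part $\g'_+$ lowers the degree by $2$, and $\g'_-$ raises it by $2$.

In finite rank $\g'$ is $\gl(p+p'|q+q')$, respectively $\mathfrak{spo}(2p|2q)$, plus the scalars. The three rows of the table arise when $U=U'=\C^{0|\infty}$, when $U=\C^{0|\infty}$, and when $U=\C^{\infty|0}$. The completed algebras of \cite{W} act by $G$-endomorphisms, and on any given vector each of their elements agrees with an element of $\g'$. So completion changes nothing below.

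Write $S_\mu$ for the Schur functors. In case $GL$ we abbreviate $S_\mu V=S_{\mu^+}V\otimes S_{\mu^-}V^*$ and $S_\mu U=S_{\mu^+}U\otimes S_{\mu^-}U'$. Let $H\subset\Lambda$ be the hook
\[
\mu^+_{p+1}\le q,\ \ \mu^-_{p'+1}\le q'\quad(GL),\qquad \mu_{p+1}\le q\quad(OSp),
\]
where a condition involving $\infty$ is void. The set $H$ is closed under subdiagrams and under unions. The $S_\mu U$ with $\mu\in H$ are pairwise non-isomorphic irreducible $\kk$-modules, and the super Cauchy formula (see \cite{ChW}) reads
\begin{equation}\label{cauchy}
\F=\bigoplus_{\mu\in H}S_\mu V\otimes S_\mu U .
\end{equation}

\begin{lemma}\label{dense}
On any finite dimensional subspace $E\subset\F$, a $G$-endomorphism $\varphi$ of $\F$ agrees with an element of the enveloping algebra of $\g'$.
\end{lemma}
\begin{proof}
Choose finite dimensional subspaces of $U$ and $U'$ whose Fock space contains $E$ and $\varphi(E)$. This Fock space is a $G$-summand of $\F$, so we may assume that the rank is finite. Let $E\subset\F^{\le N}$. Restriction is a $G$-isomorphism from the polynomial differential operators of order at most $N$ onto $\Hom_\C(\F^{\le N},\F)$. Hence $\varphi$ agrees on $E$ with a $G$-invariant differential operator. The algebra of such operators is generated by $\g'$; this is the double commutant theorem of \cite{MS}.
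\end{proof}

\section{Parametrization of tensor representations}

\subsection{Weight diagrams}
In case $GL$ the vertices are the integers. Put
\[
I_\up(\lambda)=\{\lambda^+_i+1-i: i\ge1\},\qquad I_\dn(\lambda)=\{i-\delta-\lambda^-_i: i\ge1\}.
\]
A vertex is labelled $\up$ or $\dn$ if it lies only in the corresponding set, $\times$ if it lies in both, and $\circ$ if it lies in neither.

In case $OSp$ the vertices are the numbers $a\ge0$ in $\frac\delta2+\Z$. Put
\[
I(\lambda)=\{\tfrac\delta2+i-1-\lambda'_i: i\ge1\}.
\]
A vertex $a>0$ is labelled $\dn$, $\up$, $\times$ or $\circ$ according as $I(\lambda)\cap\{a,-a\}$ is $\{a\}$, $\{-a\}$, $\{a,-a\}$ or empty. The vertex $0$ is labelled $\circ$ if $0\notin I(\lambda)$. Otherwise it may be labelled either $\dn$ or $\up$, and then $\lambda$ has two diagrams.

Repeatedly join a $\dn$ to an $\up$ on its right, provided each vertex between them is $\circ$, $\times$ or already joined. These pairs are the \emph{plain cups}. The unjoined $\up$ and $\dn$ form the \emph{reduced word}. It is $\cdots\up\up\dn\dn\cdots$ in case $GL$, and $\up^a\dn\dn\cdots$ in case $OSp$. In the latter case join these $\up$ in consecutive pairs, starting from the left. These pairs are the \emph{dotted cups}. The remaining $\up$ and $\dn$ are the \emph{rays}. By construction,
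\begin{equation}\label{rays}
\text{no ray lies between the ends of a cup, or to the left of a dotted cup.}
\end{equation}
To \emph{flip} a cup is to reverse the labels at both ends. Put
\[
k(\lambda)=\#\{\text{cups}\}+\min(\#\circ,\#\times).
\]

In case $OSp$, reversing the leftmost label of type $\up$ or $\dn$ does not change which vertices are joined. Indeed, suppose the rest of the diagram reduces to $\up^a\dn\dn\cdots$. With either label, the leftmost vertex is a ray if $a=0$, and is otherwise joined to the first of these $\up$. So flips and $k(\lambda)$ do not depend on the choice of diagram.

Two diagrams are \emph{linked} if they have $\circ$ and $\times$ in the same places and, in case $OSp$, their numbers of $\up$ have the same parity. The subset of $\Lambda$ represented by a linkage class is a \emph{block}. The blocks partition $\Lambda$, and each contains exactly one element without cups. Within a block we always use diagrams from a single linkage class.

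\subsection{Deligne categories}
Let $\D$ be Deligne's category $\underline{\Rep}\,GL_\delta$, respectively $\underline{\Rep}\,O_\delta$, with generating object $X$. It is a Krull--Schmidt rigid tensor category. We quote the following from \cite{CW,BS,He} in case $GL$ and from \cite{CH,LZ} in case $OSp$. The formula in 2) rests on the decomposition numbers of the walled and ordinary Brauer algebras; see \cite{CD}.

\begin{theorem}\label{known}
\begin{enumerate}
\item[1)] The indecomposable objects of $\D$ are the $X(\lambda)$, $\lambda\in\Lambda$. There is a full tensor functor $R:\D\to\Rep G$ with $R(X)=V$. The nonzero modules $R(\lambda):=R(X(\lambda))$ are indecomposable and pairwise non-isomorphic.
\item[2)] The lifting map $Y\mapsto[Y]$ is an isomorphism from the split Grothendieck ring of $\D$ onto that of the semisimple Deligne category with generic parameter. Let $v_\lambda$ be the classes of the simple objects there, declared orthonormal. Then $\dim\Hom(Y,Z)=([Y],[Z])$, and
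\[
[X(\lambda)]=\sum_\mu v_\mu ,
\]
the sum being over all $\mu$ obtained from $\lambda$ by flipping a subset of its cups.
\item[3)] $R(\lambda)\ne0$ if and only if $k(\lambda)\le d$. The $R(\lambda)$ with $k(\lambda)=d$ are exactly the indecomposable injectives of $\Rep G$.
\end{enumerate}
\end{theorem}

The generic category obeys the classical stable rules, of which we need two. First, $[X]v_\lambda$ is given by adding or removing a box. In case $GL$ it is the sum of the $v_\mu$ obtained by moving one element of $I_\up$ or $I_\dn$ one step to the right, to a place not occupied in that set. For $[X^*]$ the step is to the left. In case $OSp$ one element of $I$ moves one step in either direction. Second, by the rules of Littlewood and Koike, $[S_\mu X]$ is $v_\mu$ plus a sum of $v_\kappa$ with $\kappa\subsetneq\mu$.

Adding a box to $\lambda$ moves one element of $I_\up$, $I_\dn$ or $I$ by one step. The midpoint of that step depends only on the diagonal containing the box. We call this midpoint, or its absolute value in case $OSp$, the \emph{position} of the box. The number of boxes on a diagonal is the net number of elements that cross its midpoint on the way from $\emptyset$ to $\lambda$.

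Consider a cup with ends $a<b$. Define its \emph{span} to be the interval $(a,b)$ if it is plain, and $[0,b)$ if it is dotted. In case $GL$, flipping it moves an element of $I_\up$ from $b$ to $a$ and an element of $I_\dn$ from $a$ to $b$. In case $OSp$, flipping replaces $\{-b,a\}$ by $\{-a,b\}$ for a plain cup, and $\{-b,-a\}$ by $\{a,b\}$ for a dotted cup. Therefore
\begin{equation}\label{span}
\text{flipping a cup only removes boxes, and their positions lie in its span.}
\end{equation}

\begin{lemma}\label{schur}
$S_\mu V$ is the direct sum of $R(\mu)$ and of modules $R(\kappa)$ with $\kappa\subsetneq\mu$. Each $R(\mu)$ is fixed by the duality of $\Rep G$.
\end{lemma}
\begin{proof}
If $X(\kappa)$ is a summand of $S_\mu X$, then $v_\kappa$ occurs in $[S_\mu X]$, so $\kappa\subset\mu$. By \eqref{span} the single term $v_\mu$ can only come from $X(\mu)$. Now apply $R$. Since $S_\mu V$ is fixed by the duality, the second claim follows by induction and the Krull--Schmidt theorem.
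\end{proof}

\subsection{The parent of a diagram}
The \emph{central rays} of $\lambda$ are the last $\up$-ray and the first $\dn$-ray in case $GL$, and the two leftmost rays in case $OSp$. The \emph{parent} $\pi\lambda$ is obtained by reversing their labels. The plain cups of $\lambda$ survive, and the reduced word changes in one of three ways:
\begin{gather*}
\cdots\up\,\up\dn\,\dn\cdots\ \longmapsto\ \cdots\up\,\dn\up\,\dn\cdots,\\
\up^{2a}\,\dn\dn\,\dn\cdots\ \longmapsto\ \up^{2a}\,\up\up\,\dn\cdots,\qquad\quad
\up^{2a}\,\up\dn\,\dn\cdots\ \longmapsto\ \up^{2a}\,\dn\up\,\dn\cdots .
\end{gather*}
So $\pi\lambda$ has all the cups of $\lambda$, plain or dotted as before, and one new cup $c(\lambda)$ joining the central rays. Flipping $c(\lambda)$ gives back $\lambda$. Hence
\[
\lambda\subsetneq\pi\lambda,\qquad k(\pi\lambda)=k(\lambda)+1 .
\]
We call the $\pi^j\lambda$, $j\ge0$, the \emph{ancestors} of $\lambda$.

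\begin{lemma}\label{union}
If $\lambda$ and $\mu$ have a common ancestor, then their first common ancestor is $\lambda\cup\mu$.
\end{lemma}
\begin{proof}
The span of $c(\pi\lambda)$ contains that of $c(\lambda)$. In case $GL$ this is because the central rays of $\pi\lambda$ lie on the two sides of $c(\lambda)$. In case $OSp$ all rays of $\pi\lambda$ are labelled $\dn$ and lie to the right of $c(\lambda)$, so $c(\pi\lambda)$ is dotted and ends further right. By \eqref{span}, for $a\ge1$ the boxes of $\pi^a\lambda\setminus\lambda$ therefore have positions in the span of $c(\pi^{a-1}\lambda)$.

Let $\nu=\pi^a\lambda=\pi^b\mu$ be the first common ancestor. The claim is clear if $a=0$ or $b=0$. Otherwise $\alpha=\pi^{a-1}\lambda$ and $\beta=\pi^{b-1}\mu$ are distinct, so $c(\alpha)$ and $c(\beta)$ are distinct cups of $\nu$. Thus $c(\beta)$ is a cup of $\alpha$, while the ends of $c(\alpha)$ are rays of $\alpha$. The same holds with $\alpha$ and $\beta$ exchanged. By \eqref{rays}, one of the two cups lies entirely to the left of the other, and the one on the right is plain. Their spans are therefore disjoint. So $\nu\setminus\lambda$ and $\nu\setminus\mu$ are disjoint, which means $\nu=\lambda\cup\mu$.
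\end{proof}

\section{Embeddings of tensor representations}

\subsection{Translation functors}
Flips preserve blocks. By Theorem \ref{known}, $\D$ is thus the direct sum of subcategories $\D_B$, one for each block $B$. For $Y=X$ or $X^*$ the functor
\[
T=\mathrm{pr}_{\tilde B}(Y\otimes-):\D_B\longrightarrow\D_{\tilde B}
\]
has the two-sided adjoint $T^*=\mathrm{pr}_B(Y^*\otimes-)$. For a morphism $f$, the map $R(Tf)$ is a direct summand of $\mathrm{id}_{R(Y)}\otimes R(f)$. Consequently,
\begin{equation}\label{exact}
\text{if $R(f)$ is injective, then so is $R(Tf)$.}
\end{equation}

We use three operations $\lambda\mapsto\tilde\lambda$ on the diagrams of a linkage class. Each determines a target block $\tilde B$ and, in case $GL$, a choice of $Y$. The formulas below are read off from the rule for $[Y]v_\lambda$.
\begin{enumerate}
\item[(i)] Interchange the labels of two adjacent vertices, one of them $\circ$ or $\times$ and the other $\up$ or $\dn$. In case $OSp$ this must not put $\times$ at $0$. Then $Tv_\lambda=v_{\tilde\lambda}$ and $T^*v_{\tilde\lambda}=v_\lambda$.
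\item[(ii)] In case $OSp$, if the smallest vertex is labelled $\up$ or $\dn$, reverse its label. If that vertex is $\frac12$, the formulas of (i) hold. If it is $0$, we have only changed the diagram representing $\lambda$, and we take $T=\mathrm{id}$.
\item[(iii)] Replace the labels ${\circ}{\times}$ at adjacent vertices by $\dn\up$. Showing only these two vertices, we have
\[
Tv_{\circ\times}=v_{\dn\up}+v_{\up\dn},\qquad
T^*v_{\dn\up}=T^*v_{\up\dn}=v_{\circ\times},\qquad
T^*v_{\dn\dn}=T^*v_{\up\up}=0 .
\]
\end{enumerate}
In case $OSp$ the formulas in (i) and (iii) also hold at the vertices $0,1$. There the element $0$ of $I$ can move to either $1$ or $-1$, but the extra terms have the wrong parity of $\up$ and are removed by the projection.

Each operation matches the rays and cups of $\lambda$ with those of $\tilde\lambda$, except that (iii) adds one cup. So $T[X(\lambda)]=[X(\tilde\lambda)]$, and in all three cases
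\begin{equation}\label{transl}
TX(\lambda)\cong X(\tilde\lambda),\qquad \widetilde{\pi\lambda}=\pi\tilde\lambda,\qquad k(\tilde\lambda)=k(\lambda).
\end{equation}
In cases (i) and (ii) we also have $T^*X(\tilde\lambda)\cong X(\lambda)$.

\begin{lemma}\label{reduce}
A diagram with at least one cup arises from a diagram with one cup fewer by one operation {\rm(iii)}, followed by operations {\rm(i)} and {\rm(ii)}.
\end{lemma}
\begin{proof}
Operations (i) and (ii) are reversible, so it suffices to produce an adjacent pair $\dn\up$ with them. If there is a plain cup, take an innermost one and move its right end to the left by (i). If all cups are dotted, move the first $\up$ to the smallest vertex and reverse it by (ii). This creates a plain cup.
\end{proof}

\subsection{The tree of an irreducible module}
\begin{proposition}\label{embed}
If $k(\lambda)<d$, then $R(\lambda)$ embeds in $R(\pi\lambda)$.
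\end{proposition}
\begin{proof}
We use induction on the number of cups. Since $R$ is full, every embedding has the form $R(f)$. So Lemma \ref{reduce}, \eqref{exact} and \eqref{transl} give the inductive step.

Suppose that $\lambda$ has no cups. Then $[X(\lambda)]=v_\lambda$ and $[X(\pi\lambda)]=v_{\pi\lambda}+v_\lambda$, so $\Hom(X(\lambda),X(\pi\lambda))$ is spanned by one morphism $f$. We claim that every nonzero $g:X(\lambda)\to X(\mu)$ with $\mu\ne\lambda$ factors through $f$.

Such a $\mu$ lies in the block of $\lambda$, so it has a cup. By Lemma \ref{reduce} we have $X(\mu)\cong ETX(\kappa)$, where $T$ is of type (iii) and $E$ is a composite of functors of types (i) and (ii). By adjunction $g$ factors through the unit
\[
X(\lambda)\longrightarrow ETT^*E^*X(\lambda).
\]
Here $E^*X(\lambda)\cong X(\lambda_1)$, where $\lambda_1$ has no cups. Since $g\neq0$, we have $T^*v_{\lambda_1}\ne0$. So the two vertices involved in $T$ carry $\up\dn$ in $\lambda_1$, and they must be its central rays. Hence
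\[
[TT^*X(\lambda_1)]=v_{\lambda_1}+v_{\pi\lambda_1}=[X(\pi\lambda_1)] .
\]
By \eqref{transl} the target of the unit is isomorphic to $X(\pi\lambda)$. The unit is thus a multiple of $f$, which proves the claim.

Now embed $R(\lambda)$ in an injective module $\bigoplus_iR(\mu_i)$. We have $k(\mu_i)=d$, so $\mu_i\ne\lambda$. By fullness and the claim, this embedding factors through $R(f)$. Hence $R(f)$ is injective.
\end{proof}

For an irreducible $G$-module $L$, let $R(\nu_L)$ be its injective hull. The map $L\mapsto\nu_L$ is a bijection onto $\{\nu:k(\nu)=d\}$. Its translation into highest weights can be found in \cite{BS,He,HNS}. Define
\[
\T(L)=\{\lambda\in\Lambda:\ \nu_L\text{ is an ancestor of }\lambda\}.
\]
This is a finite tree with root $\nu_L$. The trees $\T(L)$ partition $\{\lambda:k(\lambda)\le d\}$.

\begin{corollary}\label{socle}
If $\lambda\in\T(L)$, then the socle and the head of $R(\lambda)$ are isomorphic to $L$.
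\end{corollary}
\begin{proof}
The nonzero module $R(\lambda)$ embeds in $R(\nu_L)$ by Proposition \ref{embed}. It is self-dual by Lemma \ref{schur}.
\end{proof}

\section{Duality in the Fock space $\F$}

\subsection{Multiplicity spaces}
Put $\Sigma=\{\lambda\in H:k(\lambda)\le d\}$. By \eqref{cauchy} and Lemma \ref{schur} we have, as a $G\times\kk$-module,
\begin{equation}\label{decomp}
\F=\bigoplus_{\lambda\in\Sigma}R(\lambda)\otimes N_\lambda,\qquad
N_\lambda=S_\lambda U\oplus(\text{copies of }S_\mu U\text{ with }\mu\supsetneq\lambda).
\end{equation}
A $G$-endomorphism $u$ of $\F$ has matrix entries
\[
u_{\mu\lambda}\in\Hom_G(R(\lambda),R(\mu))\otimes\Hom_\C(N_\lambda,N_\mu).
\]
The ring $\End_GR(\lambda)$ is local, and its radical contains every map that factors through $R(\mu)$ with $\mu\ne\lambda$. Reducing $u_{\lambda\lambda}$ modulo this radical therefore gives a surjective homomorphism $\End_G\F\to\End_\C N_\lambda$.

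By Lemma \ref{dense} this makes $N_\lambda$ an irreducible $\g'$-module, which we denote by $D(\lambda)$. Its part of lowest degree is $S_\lambda U$, and this part is killed by $\g'_+$. So $D(\lambda)$ is the irreducible highest weight module generated by the $\kk$-module $S_\lambda U$. In particular the $D(\lambda)$ are pairwise non-isomorphic and have only scalar endomorphisms.

For an irreducible $G$-module $L$ consider the $\g'$-modules
\[
\Phi(L)=\Hom_G(L,\F),\qquad \Theta(L)=(L^*\otimes\F)_G ,
\]
where the subscript denotes coinvariants. Thus $L\otimes\Phi(L)$ is the largest $L$-isotypic submodule of $\F$, and $L\otimes\Theta(L)$ is the largest $L$-isotypic quotient. By Corollary \ref{socle}, both $\Phi(L)$ and $\Theta(L)$ can be identified, as $\kk$-modules, with
\[
\bigoplus_{\lambda\in\T(L)\cap H}N_\lambda .
\]
For $\lambda,\mu\in\T(L)$ write $\lambda\preceq\mu$ if $R(\lambda)$ embeds in $R(\mu)$. This is a partial order.

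\begin{lemma}\label{lattice}
The submodules of $\Phi(L)$ are the sums $\bigoplus_{\lambda\in A}N_\lambda$ over the upward closed subsets $A$ of $\T(L)\cap H$. Those of $\Theta(L)$ are the sums over the downward closed subsets. In both modules $N_\lambda$ contributes the composition factor $D(\lambda)$.
\end{lemma}
\begin{proof}
By Lemma \ref{dense} we may replace $\g'$ by $\End_G\F$. A map $R(\lambda)\to R(\mu)$ is nonzero on the socle exactly when it is injective. So the $(\mu,\lambda)$ entry of the action on $\Phi(L)$ is always zero unless $\lambda\preceq\mu$. If $\lambda\preceq\mu$, any linear map $N_\lambda\to N_\mu$ occurs as the only nonzero entry of some endomorphism. The diagonal entries are the actions defining $D(\lambda)$. This proves the statements about $\Phi(L)$.

For $\Theta(L)$ use heads and surjections instead. By self-duality, $R(\lambda)$ surjects onto $R(\mu)$ exactly when $\mu\preceq\lambda$.
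\end{proof}

\begin{lemma}\label{order}
We have $\lambda\preceq\mu$ if and only if $\mu$ is an ancestor of $\lambda$.
\end{lemma}
\begin{proof}
One direction is Proposition \ref{embed}. For the other we may assume that $\mu$ covers $\lambda$. The statement does not involve $U$ or $U'$, so we take them finite dimensional and large enough that $\T(L)\subset H$. By Lemma \ref{lattice}, $\Phi(L)$ has a subquotient $M=N_\lambda\oplus N_\mu$ which is generated by $S_\lambda U\subset N_\lambda$.

Suppose that neither of $\lambda,\mu$ contains the other. By the Littlewood--Richardson rule, $\g'_+$ maps the $\kk$-type $\lambda$ into types $\kappa\subsetneq\lambda$. By \eqref{decomp} no such type occurs in $M$. So $M$ is generated from $S_\lambda U$ by $\g'_-$ alone, and all its $\kk$-types contain $\lambda$. This is impossible, since the type $\mu$ occurs.

Hence $\lambda\cup\mu$ is $\lambda$ or $\mu$, and by Lemma \ref{union} one of them is an ancestor of the other. If $\lambda$ were an ancestor of $\mu$, we would have $\mu\preceq\lambda$, a contradiction.
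\end{proof}

\subsection{The duality theorem}
Say that $L$ \emph{occurs} if $\T(L)\cap H\ne\emptyset$. In that case put
\[
\theta(L)=\bigcup_{\lambda\in\T(L)\cap H}\lambda .
\]

\begin{theorem}\label{main}
Let $G$ be $GL(m|n)$ or $OSp(m|2n)$, and let $U$, $U'$ be superspaces of any finite or countable dimensions.
\begin{enumerate}
\item[1)] For an irreducible $G$-module $L$ and an irreducible $\g'$-module $D$,
\[
\dim\Hom_{G\times\g'}(\F,L\otimes D)=\dim\Hom_{G\times\g'}(L\otimes D,\F).
\]
This dimension is $1$ if $L$ occurs and $D\cong D(\theta(L))$, and is $0$ otherwise.
\item[2)] For distinct occurring $L$, the modules $D(\theta(L))$ are non-isomorphic.
\item[3)] The modules $\Phi(L)$ and $\Theta(L)$ have finite length. Their composition factors are the $D(\lambda)$ with $\lambda\in\T(L)\cap H$, each with multiplicity one. If $L$ occurs, this index set is the tree of all $\lambda$ having $\theta(L)$ as an ancestor.
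\item[4)] The submodules of $\Phi(L)$ correspond to the subsets of this tree that are closed under moving towards the root $\theta(L)$. The submodules of $\Theta(L)$ correspond to the complements of these subsets.
\end{enumerate}
\end{theorem}
\begin{proof}
If $L$ does not occur, then $\Phi(L)=\Theta(L)=0$. Suppose that $L$ occurs. Any two elements of $\T(L)\cap H$ have a first common ancestor in $\T(L)$. By Lemma \ref{union} it is their union, so it lies in $H$. As $\T(L)$ is finite, $\theta(L)$ belongs to $\T(L)\cap H$ and is an ancestor of all its elements. Conversely, if $\theta(L)$ is an ancestor of $\lambda$, then $\lambda\in\T(L)$ and $\lambda\subset\theta(L)$, so $\lambda\in H$. Parts 3) and 4) now follow from Lemmas \ref{lattice} and \ref{order}.

By 4), $D(\theta(L))$ is the only irreducible submodule of $\Phi(L)$ and the only irreducible quotient of $\Theta(L)$. The two spaces in 1) are $\Hom_{\g'}(\Theta(L),D)$ and $\Hom_{\g'}(D,\Phi(L))$, so 1) follows. Part 2) holds because the trees $\T(L)$ are disjoint.
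\end{proof}

For the Fock spaces in the table we have $H=\Lambda$. Reading off the highest weight of $S_\lambda U$, with the matrix units $E_{ij}$ of \cite{W}, gives the following.

\begin{corollary}
In each row of the table every irreducible $G$-module $L$ occurs, and $\theta(L)=\nu_L$. The module $D(\lambda)$ has the central charge listed there. For $i\ge1$ its highest weight is given by
\[
\begin{array}{ll}
\widehat{\gl}: & E_{ii}\mapsto(\lambda^+)'_i,\qquad E_{1-i,1-i}\mapsto-(\lambda^-)'_i;\\[2pt]
d_\infty: & E_{ii}-E_{1-i,1-i}\mapsto\lambda'_i;\\[2pt]
c_\infty: & E_{ii}-E_{1-i,1-i}\mapsto\lambda_i .
\end{array}
\]
The duality matches the irreducible $G$-modules with the $D(\lambda)$ for which $k(\lambda)=d$.
\end{corollary}

\begin{corollary}
The space of invariants $\F^G$ is a uniserial $\g'$-module. From head to socle its factors are the $D(\pi^j\emptyset)$ with $0\le j\le d$ and $\pi^j\emptyset\in H$. For the Fock spaces in the table its length is $d+1$.
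\end{corollary}
\begin{proof}
The module $R(\emptyset)$ is trivial and $k(\emptyset)=0$. In case $GL$ the cups of $\pi^j\emptyset$ are nested. In case $OSp$ they are all dotted, if we start from the diagram of $\emptyset$ with no $\up$. By \eqref{rays} only the outermost cup, respectively the rightmost, can equal $c(\alpha)$ for an $\alpha$ with parent $\pi^j\emptyset$. So the tree of the trivial module is the chain $\emptyset,\pi\emptyset,\dots,\pi^d\emptyset$.
\end{proof}

\begin{remark}
If $d=0$, every tree is a point and \eqref{decomp} is a decomposition into irreducible $G\times\g'$-modules. This is the range treated in \cite{W} and \cite{MS}. For the disconnected supergroup $OSp(1|2n)$ there are two modules $L$ for each highest weight, told apart by the action of $-1$ (cf.\ \cite{LM}). Both occur in infinite rank, although \cite{W} lists only one.

In case $OSp$ with $U=\C^{1|0}$ and $\delta=-2s\le0$, the map $\pi$ sends the row $(a)$, $0\le a\le s$, to $(2s+2-a)$. This is the pairing of exceptional degrees of harmonic polynomials found in \cite{C,LS}.
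\end{remark}

\begin{remark}
Let $G=GL(2|2)$ and $\nu_L=((2,1),(2,1))$. The tree $\T(L)$ consists of its root and the two leaves $\alpha=((2),(1,1))$ and $\beta=((1,1),(2))$. For $\g'=\widehat{\gl}$, the module $\Phi(L)$ has socle $D(\nu_L)$ and head $D(\alpha)\oplus D(\beta)$, so it is not a highest weight module. For $U=\C^{1|0}$ and $U'=\C^{0|1}$ we get $\theta(L)=\alpha$. Thus, unlike in the semisimple case, the label of the partner depends on the rank.
\end{remark}

\section{Fock spaces with zero modes}

In case $OSp$, take $U=\C^{0|q}$ and index the fields by $\Z$. The Fock space becomes $\F\otimes\mathbb S$, where $\mathbb S$ is the Fock space of the zero modes. It carries commuting actions of $\mathfrak{osp}(V)$ and $\mathfrak{so}(2q+1)$. The subalgebra $\mathfrak{so}(2q)$ acts on $\F$ as before, and the remaining root vectors change the degree in $\F$ by $\pm1$. For $q=\infty$ and $V$ purely even, these are Wang's pairs with $b_\infty$.

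Take $V=\C^{1|2}$, that is, one neutral fermion and one ghost pair. Let $M(h)$ be the Verma module of $\mathfrak{osp}(1|2)$ with lowest weight $h$, normalized so that $V$ has weights $-1,0,1$. It is irreducible for $h\in\frac12+\Z$.

\begin{proposition}\label{fail}
Let $V=\C^{1|2}$ and $1\le q\le\infty$. There is an irreducible $\mathfrak{so}(2q+1)$-module $D$ such that both $M(-\frac12)\otimes D$ and $M(\frac32)\otimes D$ are submodules of $\F\otimes\mathbb S$.
\end{proposition}
\begin{proof}
The module $\mathbb S=\C[x]\otimes\C^{1|1}$ is the sum of two copies of $M(\frac12)$. Irreducible Verma modules have no nontrivial extensions in category $\mathcal O$, so
\[
V\otimes M(\tfrac12)\cong M(-\tfrac12)\oplus M(\tfrac12)\oplus M(\tfrac32).
\]
Let $u_1$ be the first basis vector of $U$. For $h=-\frac12$ and $h=\frac32$ choose an embedding $j_h:M(h)\to V\otimes u_1\otimes\mathbb S$. The operators that lower the degree kill $j_h$, because there is no nonzero map $M(h)\to\mathbb S$. So the $j_h$ are highest weight vectors for $\mathfrak{so}(2q+1)$, of the same weight. It remains to show that each generates an irreducible module. We may assume $q<\infty$, since the case $q=\infty$ follows by taking the union.

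If the module generated by $j_h$ were reducible, it would contain a highest weight vector of degree greater than $1$ with the same Casimir eigenvalue. That vector is also a highest weight vector for $\mathfrak{so}(2q)$. Here $\delta=-1$ and $d=0$. So by Theorem \ref{main} its degrees in the $q$ modes are $\mu'_1,\dots,\mu'_q$, where $k(\mu)=0$.

The diagram of such a $\mu$ has one $\times$, no $\circ$ and no cup. Hence $\mu'$ is $(a)$, $(a,1)$ or $(1,1,1)$. The $\rho$-shifted highest weight for $\mathfrak{so}(2q+1)$ has coordinates
\[
(\tfrac\delta2-\mu'_i)+(i-\tfrac12)=i-1-\mu'_i .
\]
Up to an additive constant the Casimir eigenvalue is therefore $\sum_i\bigl((i-1-\mu'_i)^2-(i-1)^2\bigr)$. In the three cases this equals $a^2$, $a^2-1$ and $-3$. The value for $j_h$ is $1$, and it is attained only by $\mu'=(1)$, which has degree $1$. This contradiction completes the proof.
\end{proof}

\end{document}
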